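# A smooth symplectic variety with no deformation quantization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth Poisson variety can be quantized as a stack of algebroids. We show that stacks cannot be avoided: there is a smooth quasi-projective symplectic variety whose structure sheaf has no quantization as a sheaf of algebras, algebraic or holomorphic, even modulo $\hbar^3$. For projective symplectic varieties, where quantizations exist, we determine the image of the noncommutative period map.

## 1. Introduction

We work over $\mathbb C$. A *quantization* of a smooth Poisson variety $X$ is a sheaf $\mathcal A$ of flat, complete, associative $\mathbb C[[\hbar]]$-algebras with an isomorphism $\mathcal A/\hbar\mathcal A\cong\mathcal O_X$, such that $[a,b]\equiv\hbar\{a,b\}$ modulo $\hbar^2$. A *quantization modulo $\hbar^3$* is defined in the same way over $\mathbb C[\hbar]/\hbar^3$. On a complex manifold we require, as usual, that the local products and transition maps be given by (bi)differential operators.

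### Previous results

Every $C^\infty$ Poisson manifold has a quantization [Ko1]. In the algebraic and holomorphic settings, the following is known.

* A *twisted* quantization, that is, a stack of algebroids, always exists. This is due, in various settings, to Kashiwara [Kas], Kontsevich [Ko2], Polesello–Schapira [PS], Calaque–Halbout [CH] and Yekutieli [Y4].
* A symplectic $X$ has a quantization if $H^i_{dR}(X)\to H^i(X,\mathcal O_X)$ is onto for $i=1,2$ (Nest–Tsygan [NT], Bezrukavnikov–Kaledin [BK]). This covers affine and projective varieties. Sufficient conditions in the Poisson case are given in [Y1] and [CH].
* The first obstruction to untwisting a given twisted quantization involves a Rozansky–Witten class [NT, BGNT]. This obstruction depends on the twisted quantization, and on a projective symplectic variety it can always be removed by choosing another one.
* There are singular Poisson algebras with no quantization (Mathieu [Ma]).

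Yekutieli [Y2] developed an obstruction theory for gerbes to study untwisting. He asked whether a symplectic variety can carry a *really twisted* deformation, meaning one with no global object [Y2, Question 7.8]. Behind this lies the basic existence problem: does every smooth Poisson variety have some untwisted quantization? To my knowledge this was open, in both the algebraic and the holomorphic category.

### New results

**Theorem A.** *In every even dimension $\ge12$ there is a smooth connected quasi-projective variety $Y$ with an exact algebraic symplectic form such that neither $Y$ nor the complex manifold $Y^{an}$ has a quantization modulo $\hbar^3$.*

Thus $Y$ has twisted quantizations, and **all** of them are really twisted. This answers Yekutieli's question and solves the existence problem in the negative.

Our second result concerns a smooth projective symplectic variety $(X,\omega)$. Bezrukavnikov and Kaledin classify its quantizations by an injective period map
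$$\operatorname{Per}:\{\text{quantizations}\}/\!\cong\ \longrightarrow\ [\omega]+\hbar H^2(X,\mathbb C)[[\hbar]].$$
Following Nest and Tsygan, they ask in their concluding section for its image, and hope for an analogue of Bogomolov's period quadric.

**Theorem B.** *Let $(X,\omega)$ be a smooth connected projective symplectic variety of dimension $2n$, and let $p\in[\omega]+\hbar H^2(X,\mathbb C)[[\hbar]]$. Use topological Chern classes.*

1. *The series $p$ is the period of a quantization if and only if the component of $\sqrt{\operatorname{td}_X}\,\exp(p/2\pi i\hbar)$ in $H^{2n+2}(X,\mathbb C)((\hbar))$ vanishes.*
2. *If $X$ is irreducible symplectic, this condition is equivalent to $q_X(p)=4\pi^2\hbar^2$. Here $q_X$ is the Beauville–Bogomolov form, normalized as in (6.2). For a K3 surface the equation is $\int_Xp^2=8\pi^2\hbar^2$.*
3. *The canonical quantization of [BK], whose period is the constant $[\omega]$, exists if and only if $X$ has a finite étale cover by an abelian variety.*

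Theorem B is a short deduction from the algebraic index theorem and [BK]. Most of the paper is devoted to Theorem A.

### Outline

A quantization modulo $\hbar^3$ forces an equation $d\theta=d\,P(\beta,\beta)$. Here $\theta$ is the Rozansky–Witten class, $P$ is the Poisson bivector, and $\beta$ is an unknown first-order deformation (§2).

To obtain $d\theta\ne0$, we glue formal contact threefolds over a surface by flows of cubic Hamiltonians, and then apply Artin approximation (§4). This is a geometric version of Groenewold's observation that a Poisson relation among cubic polynomials acquires a constant term when quantized [Gr]. A tetrahedral symmetry (§3) serves two purposes: it makes the classical gluing unobstructed, and it prevents any $\beta$ from cancelling $\theta$ (§5).

## 2. The second-order obstruction

In §§2–5, Chern classes lie in $H^k(\Omega^k)$ and are defined by traces of powers of the Atiyah class. For a symplectic variety or complex manifold $X$ with Poisson bivector $P$, put
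$$\theta_X=\iota_P\operatorname{ch}_2(T_X)\in H^2(X,\mathcal O_X).$$
Up to a constant, this is the Rozansky–Witten class of the theta graph [Kap]. Cup product and $P$ define a symmetric pairing $P(\cdot,\cdot)$ on $H^1(X,\Omega^1)$ with values in $H^2(X,\mathcal O_X)$. We write $d:H^q(\Omega^k)\to H^q(\Omega^{k+1})$ for the map induced by the de Rham differential.

**Proposition 2.1.** *If $X$ has a quantization modulo $\hbar^3$, there is $\beta\in H^1(X,\Omega^1)$ such that*
$$d\beta=0\ \text{ in }H^1(X,\Omega^2),\qquad d\theta_X=d\,P(\beta,\beta)\ \text{ in }H^2(X,\Omega^1).\tag{2.1}$$

*Proof.* Let $\mathcal D^\bullet$ be the Hochschild complex of polydifferential operators, graded by the number of arguments. As a complex, $\mathcal D^\bullet=\mathcal O_X\oplus\mathcal D^{\ge1}$. We use the theorem of Calaque and Van den Bergh [CV, Corollary 1.4], valid in both categories. It says that
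$$\Psi=\operatorname{HKR}\circ\,(\operatorname{td}_X^{1/2}\lrcorner\,):\ \bigoplus_{q,k}H^q(X,\wedge^kT_X)\longrightarrow\mathbb H^\bullet(X,\mathcal D^\bullet)$$
is an isomorphism carrying the Schouten bracket to the Gerstenhaber bracket.

A quantization modulo $\hbar^3$ is given by local differential star products, glued by a cocycle of differential gauge transformations. In the algebraic case this is [Y3, Theorem 0.1]. These data form a descent datum for the Deligne groupoids of the nonnegatively graded DG Lie algebra $\mathcal D^{\ge1}[1]$. By Hinich's descent theorem [Hi], they define a Maurer–Cartan element $\hbar\mu_1+\hbar^2\mu_2$ in its Thom–Sullivan totalization. The Maurer–Cartan equation says that $\mu_1$ is closed and $[\mu_1,\mu_1]$ is exact. So $\gamma=[\mu_1]\in\mathbb H^2(X,\mathcal D^{\ge1})$ satisfies $[\gamma,\gamma]=0$.

After multiplying $\gamma$ by a nonzero constant, we can write
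$$\gamma=\Psi(P+\xi+b),\qquad \xi\in H^1(T_X),\quad b\in H^2(\mathcal O_X).$$
Since $K_X$ is trivial, $\operatorname{td}_X^{1/2}=1-\operatorname{ch}_2(T_X)/24+\cdots$. The component of $\gamma$ in $H^2(\mathcal O_X)$ is zero, so $b=\pm\theta_X/24$. The components of $[P+\xi+b,P+\xi+b]=0$ in $H^1(\wedge^2T_X)$ and $H^2(T_X)$ now give
$$[P,\xi]=0,\qquad [\xi,\xi]=\pm\tfrac1{12}[P,\theta_X].$$

Identify forms with polyvector fields by $u\mapsto u^\sharp$, using $P$, and write $\xi=\beta^\sharp$. Then $[P,\cdot\,]$ becomes $\pm d$, so $d\beta=0$. The bracket of vector fields becomes the Koszul bracket
$$[u,v]=\iota_{u^\sharp}dv-\iota_{v^\sharp}du+d\,P(u,v).$$
This is an identity of bilinear maps of sheaves, so it passes to cup products. Hence $[\beta,\beta]=d\,P(\beta,\beta)$. Multiplying $\beta$ by a suitable nonzero complex number gives (2.1). ∎

## 3. A surface with tetrahedral symmetry

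Let $W$ be a rank two bundle with determinant $L$. For a local frame $x,y$ of $W$, put $\ell=x\wedge y$. The bundle $S^3W\otimes L^{-1}$ has a nondegenerate skew pairing with values in $L$, independent of the frame:
$$\langle a\ell^{-1},b\ell^{-1}\rangle=(a_{xxx}b_{yyy}-3a_{xxy}b_{xyy}+3a_{xyy}b_{xxy}-a_{yyy}b_{xxx})\,\ell.\tag{3.1}$$
Here $a,b$ are cubic forms in $x,y$, and subscripts denote derivatives.

**Lemma 3.1.** *There are a smooth connected projective surface $Z$ with a faithful action of a finite group $G$, an equivariant line bundle $M$, and an equivariant rank two bundle $W$ with an equivariant isomorphism $\det W\cong L:=K_Z$, with the following properties.*

* **(a)** *Forgetting the action, $W\cong\Lambda^{\oplus2}$ with $\Lambda$ ample. Thus $L\cong\Lambda^2$, and Kodaira vanishing gives $H^1(\Lambda^j)=H^2(\Lambda^j)=0$ for $j\ge3$.*
* **(b)** *$H^1(Z,L^j)^G=H^1(Z,W\otimes L^j)^G=0$ for all $j\in\mathbb Z$.*
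* **(c)** *$H^1(Z,\Omega^1_Z)^G$ is spanned by $c_1(L)$ and $c_1(M)$.*
* **(d)** *$H^2(Z,S^4W\otimes L^{-1})^G=0$.*
* **(e)** *There is $\alpha\in H^1(Z,S^3W\otimes L^{-1})^G$ with $\langle\alpha,\alpha\rangle\ne0$ in $H^2(Z,L)$.*

*Proof.* Let $\tilde G\subset SL(V)$, with $\dim V=2$, be the binary tetrahedral group. Let $G=\tilde G/\{\pm1\}\cong A_4$, and let $\chi$ be a character of order three. Then $V$ is self-dual, $S^2V$ is irreducible, and
$$V\otimes V=\mathbf 1\oplus S^2V,\qquad V\otimes S^3V=S^4V\oplus S^2V,\qquad S^4V=\chi\oplus\chi^{-1}\oplus S^2V.\tag{3.2}$$
We use two curves of genus three with equivariant theta characteristics.

In a suitable basis $u,v$ of $V$, the squarefree form $u^8+14u^4v^4+v^8$ is invariant. Let
$$C_1=\{w^2=u^8+14u^4v^4+v^8\}\subset\mathbb P(1,1,4),\qquad\kappa_1=\mathcal O(1),$$
with $\tilde G$ fixing $w$. The form $(u\,dv-v\,du)/w$ gives an equivariant isomorphism $\kappa_1^2\cong K_{C_1}$, and $H^0(\kappa_1)=V$. The group $G$ acts faithfully on $C_1$. The element $-1$ acts on $\kappa_1$ by $-1$.

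Let $C_2$ be the smooth plane quartic $s^3=t^4+1$, where $\tilde G$ fixes $t$ and acts on $s$ by $\chi$. The form $dt/s^2$ has divisor $4\infty$ and character $\chi^{-2}$. So $\kappa_2=\mathcal O(2\infty)\otimes\chi^{-1}$ satisfies $\kappa_2^2\cong K_{C_2}$ equivariantly. Since $C_2$ is not hyperelliptic, $H^0(\kappa_2)=\chi^{-1}$.

Put
$$Z=C_1\times C_2,\qquad \Lambda=\kappa_1\boxtimes\kappa_2,\qquad W=\Lambda\otimes V,\qquad M=\operatorname{pr}_1^*K_{C_1}.$$
The element $-1$ acts trivially on $Z$, $W$ and $M$, so these carry actions of $G$. Property (a) is clear. Serre duality on the curves and the Künneth formula give
$$H^1(Z,\Lambda)=(V\otimes\chi)\oplus(V\otimes\chi^{-1}).\tag{3.3}$$

(b) By Kodaira vanishing and duality, $H^1(\Lambda^k)=0$ unless $0\le k\le2$. So only $\mathcal O_Z$, $L$ and $W$ need checking. We have $H^1(\mathcal O_{C_1})\cong S^2V$ and $C_2/G\cong\mathbb P^1$, so $H^1(\mathcal O_Z)^G=0$. By duality $H^1(L)^G=0$. Finally, $H^1(W)=V\otimes V\otimes(\chi\oplus\chi^{-1})$ has no invariants, by (3.2).

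(c) The group acts on the cohomology of $C_2$ through powers of $\chi$. So the mixed Künneth summands $H^0(K_{C_1})\otimes H^1(\mathcal O_{C_2})$ and $H^1(\mathcal O_{C_1})\otimes H^0(K_{C_2})$ are sums of three-dimensional irreducible representations. The other two summands are spanned by $c_1(K_{C_1})$ and $c_1(K_{C_2})$.

(d) We have $H^2(S^4W\otimes L^{-1})=H^2(K_Z)\otimes S^4V=S^4V$, which has no invariants.

(e) By (3.2) and (3.3), the space $(H^1(\Lambda)\otimes S^3V)^{\tilde G}$ is nonzero. The pairing induced on it by (3.1) is symmetric, because (3.1) is skew and the classes have degree one. It is nondegenerate by equivariant Serre duality. So it has a non-isotropic vector. ∎

## 4. A family of contact threefolds

### 4.1. The formal family

Consider the completed symmetric algebra $\mathcal R_0=\prod_{m\ge0}S^m(W\oplus L)$. Locally it is $\mathcal O_Z[[x,y,z]]$, where $x,y$ is a frame of $W$ and the generator $z$ corresponds to $\ell=x\wedge y$. With differentials taken relative to $Z$, the $L^{-1}$-valued contact form
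$$\hat\varphi=\bigl(dz+\tfrac12(x\,dy-y\,dx)\bigr)\otimes\ell^{-1}$$
is independent of the frame and is $G$-invariant.

Put $\mathfrak n_k=S^kW\otimes L^{-1}$ and $\mathfrak n=\prod_{k\ge3}\mathfrak n_k$. To a section $h(x,y)\ell^{-1}$ of $\mathfrak n$, attach the $\mathcal O_Z$-linear derivation
$$v_h=h_x\partial_y-h_y\partial_x+\bigl(h-\tfrac12(xh_x+yh_y)\bigr)\partial_z.$$
It is characterized by $\hat\varphi(v_h)=h\ell^{-1}$ and $\operatorname{Lie}_{v_h}\hat\varphi=0$. These derivations make $\mathfrak n$ a sheaf of pronilpotent Lie algebras, with $[\mathfrak n_k,\mathfrak n_l]\subset\mathfrak n_{k+l-2}$. Each $\exp v_h$ is an automorphism of $\mathcal R_0$ that preserves $\hat\varphi$ and is the identity to first order.

Cover $Z$ by $G$-stable affine open sets $U_i$, and represent $\alpha$ by an invariant Čech cocycle $(a_{ij})$. We extend it to an invariant cocycle of automorphisms
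$$g_{ij}=\exp v_{h_{ij}},\qquad h_{ij}=a_{ij}+(\text{terms of degree}\ge4).$$
Suppose the cocycle condition holds modulo $\mathfrak n_{\ge k}$, as it does for $k=4$. Since $\mathfrak n_k$ is central modulo $\mathfrak n_{\ge k+1}$, the error in degree $k$ is an invariant Čech $2$-cocycle with values in $\mathfrak n_k$. The group $H^2(Z,\mathfrak n_k)^G$ vanishes for $k=4$ by (d). It vanishes for $k\ge5$ by (a), since $\mathfrak n_k$ is a sum of copies of $\Lambda^{k-2}$. So we can correct the $h_{ij}$ in degree $k$ and continue.

Gluing by the $g_{ij}$ gives an equivariant augmented $\mathcal O_Z$-algebra $\mathcal R$ carrying the form $\hat\varphi$. Its augmentation ideal $I$ satisfies $I^m/I^{m+1}=S^m(W\oplus L)$.

### 4.2. Algebraization

**Proposition 4.1.** *There are a smooth connected quasi-projective $G$-variety $Q$, a smooth equivariant map $f:Q\to Z$ of relative dimension three, an equivariant section $Z\subset Q$ with ideal $J$, and an invariant relative contact form $\varphi\in H^0(Q,\Omega^1_{Q/Z}\otimes f^*L^{-1})$ such that*
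$$\mathcal O_Q/J^5\cong\mathcal R/I^5$$
*as equivariant $\mathcal O_Z$-algebras, and $\varphi\equiv\hat\varphi$ modulo $J^4$.*

*Proof.* **Step 1: a scheme over a power series ring.** The bundle $W\oplus L$ is ample. Hence $A=\bigoplus_mH^0(Z,S^m(W\oplus L))$ is a finitely generated domain of dimension five, with $\operatorname{Proj}A=\mathbb P(W\oplus L)$. Choose a homogeneous system of parameters $\bar t_1,\dots,\bar t_5$ of $A^G$, of a common degree $m\ge3$. These elements are algebraically independent and have no common zero on $\mathbb P(W\oplus L)$.

By (a), $H^1(I^k/I^{k+1})=0$ for $k\ge3$. So the $\bar t_i$ lift to sections $t_i\in H^0(Z,I^m)^G$. Put $S=\mathbb C[[t_1,\dots,t_5]]$. Algebraic independence of the leading forms shows that $S\to H^0(Z,\mathcal R)$ is injective. The absence of common zeros shows that $I^N\subset(t_1,\dots,t_5)\mathcal R\subset I$ for some $N$.

Thus $\mathcal R$ is a coherent algebra on the formal scheme $Z\times\operatorname{Spf}S$. By Grothendieck's existence theorem, it comes from a finite equivariant morphism $Q_S\to Z\times\operatorname{Spec}S$. The proper map $Q_S\to\operatorname{Spec}S$ is surjective, because $S$ injects into $H^0(\mathcal O_{Q_S})=H^0(Z,\mathcal R)$.

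**Step 2: approximation.** To a $\mathbb C[t_1,\dots,t_5]$-algebra $R$, assign the set of isomorphism classes of finite, finitely presented $G$-schemes over $Z\times\operatorname{Spec}R$ that surject onto $\operatorname{Spec}R$. Here $G$ acts trivially on $R$. This functor commutes with filtered colimits [EGA, IV, 8.8.2 and 8.10.5].

For such a functor, Artin's theorem [Ar, Theorem 1.12] says that an element over $S$ agrees, to any prescribed finite order, with an element over the henselization at the origin. We obtain a connected affine étale neighbourhood $(T,0)$ of the origin of $\mathbb A^5$ and a finite equivariant map $\bar Q\to Z\times T$. The map $\bar Q\to T$ is surjective, and $\bar Q$ agrees with $Q_S$ modulo $\mathfrak m_0^5$.

The reduced fibre of $\bar Q$ over $0$ is therefore a section $Z$ of the projection $f:\bar Q\to Z$. Its ideal $J$ satisfies $\mathcal O_{\bar Q}/J^5\cong\mathcal R/I^5$.

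**Step 3: smoothness.** The tangent space of $\bar Q$ has dimension five at each closed point of $Z$. Some irreducible component $Q_1$ of $\bar Q$ surjects onto $T$. It has dimension at least five and meets $Z$. At each closed point of $Q_1\cap Z$, the scheme $\bar Q$ is therefore smooth of dimension five and locally equal to $Q_1$. So $Q_1\cap Z$ is open and closed in $Z$, and hence equals $Z$.

Thus $\bar Q$ is smooth along $Z$. So is $f$, since $Z$ is a section of it.

**Step 4: the contact form.** Let $\mathcal F=\Omega^1_{\bar Q/Z}\otimes f^*L^{-1}$. The sheaf $\mathcal F/J^4\mathcal F$ is determined by $\mathcal O_{\bar Q}/J^5$, so $\hat\varphi$ defines an invariant section of it. For $k\ge4$,
$$J^k\mathcal F/J^{k+1}\mathcal F=S^k(W\oplus L)\otimes(W\oplus L)\otimes L^{-1}$$
is a sum of line bundles $\Lambda^j$ with $j\ge3$, so its $H^1$ vanishes. Our section therefore extends to the formal completion along $Z$.

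By the theorem on formal functions for $\bar Q\to T$, some global section of $\mathcal F$ agrees with it modulo $J^4$. Average this section over $G$ to obtain $\varphi$. Finally, let $Q$ be the connected component containing $Z$ of the open set where $f$ is smooth of relative dimension three and $\varphi\wedge d\varphi\neq0$. ∎

### 4.3. A Chern class

Let $D=\ker\varphi\subset T_{Q/Z}$. Along $Z$ it is spanned by $\partial_x,\partial_y$, so $\wedge^2D^*|_Z=L$.

**Lemma 4.2.** *Restriction of $2$-forms to $D|_Z$ sends $\operatorname{ch}_2(T_{Q/Z})\in H^2(Q,\Omega^2_Q)$ to $\pm\frac12\langle\alpha,\alpha\rangle\in H^2(Z,L)$.*

*Proof.* We need only the Atiyah class of $T_{Q/Z}$ in the directions of the fibres of $f$, restricted to $Z$. This depends only on $\mathcal O_Q/J^3$, so we may compute in the formal family.

Over each $U_i$ that family is a completed vector bundle, with its standard flat connection along the fibres. Along $Z$, two of these connections differ by the Hessian of the transition map. The quadratic part of $g_{ij}$ is the vector field $a_x\partial_y-a_y\partial_x$, where $a=a_{ij}$. Its Jacobian matrix is
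$$A_a=\begin{pmatrix}-a_{xy}&-a_{yy}\\ a_{xx}&a_{xy}\end{pmatrix},$$
extended by zero in the $z$ direction. So the Atiyah cocycle is $\pm(\partial_xA_a\,dx+\partial_yA_a\,dy)$.

Put $b=a_{jk}$. From $\operatorname{tr}(A_aA_b)=2a_{xy}b_{xy}-a_{xx}b_{yy}-a_{yy}b_{xx}$ we get
$$\operatorname{tr}(\partial_xA_a\,\partial_yA_b-\partial_yA_a\,\partial_xA_b)=-(a_{xxx}b_{yyy}-3a_{xxy}b_{xyy}+3a_{xyy}b_{xxy}-a_{yyy}b_{xxx}).$$
By (3.1), the image of $\operatorname{ch}_2$ is represented by $\pm\frac12\langle a_{ij},a_{jk}\rangle$. ∎

## 5. Proof of Theorem A

### 5.1. The variety

Fix $r\ge2$. Let $Z'$ be the total space of $E=M^{\oplus r}$ over $Z$, and let $Q'=Q\times_ZZ'$. The group $\Gamma=G\times\mu_3$ acts on $Q'$, with $\mu_3$ scaling $E$. We use the same letters for bundles and for their pullbacks, so that $D\subset T_{Q'/Z'}=T_{Q/Z}$. Define
$$X=\{\eta\in T^*Q':\ \eta|_D=0,\ \ \eta|_{T_{Q'/Z'}}\ne0\}.$$
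This is an open subset of the vector bundle $D^\perp$ over $Q'$. It is a smooth connected quasi-projective $\Gamma$-variety of dimension $8+2r$. For $\eta\in X$, the restriction $\eta|_{T_{Q'/Z'}}$ is the product of $\varphi$ with a nonzero vector of $L$.

Let $v_1,v_2$ be a local frame of $D$. Then $X$ is locally cut out in $T^*Q'$ by the functions $\eta(v_1)$ and $\eta(v_2)$. Their Poisson bracket is $\pm\eta([v_1,v_2])$, which vanishes nowhere on $X$ because $\varphi$ is contact. Hence $X$ is a symplectic subvariety of $T^*Q'$. Its symplectic form is the differential of the $\Gamma$-invariant Liouville form.

For $1$-forms $u,u'$ pulled back from $Q'$, Dirac's formula for the bracket on a symplectic subvariety gives
$$P(u,u')=\pm\frac{(u\wedge u')(v_1,v_2)}{\eta([v_1,v_2])}.\tag{5.1}$$
In particular, $\iota_P$ kills all $2$-forms pulled back from $Z'$.

The vertical tangent bundle of $X\to Q'$ is $D^\perp$, an extension of $L$ by $\Omega^1_{Z'}$. So $T_X$ has an equivariant filtration with graded pieces
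$$\Omega^1_{Z'},\qquad L,\qquad T_{Q/Z},\qquad T_{Z'}.\tag{5.2}$$

**Lemma 5.1.** *Every nontrivial element of $\Gamma$ has fixed locus of codimension at least four in $X$.*

*Proof.* Suppose $(g,\zeta)\ne1$ fixes a point of $X$ lying over $o\in Z$. Then $g$ fixes a nonzero vector of $L_o=K_{Z,o}$, so it acts on $T_oZ$ with determinant one. If $g\ne1$, this action is nontrivial because $G$ is finite and acts faithfully. Both its eigenvalues then differ from $1$. If $g=1$, then $\zeta$ acts on $E_o$ with $r\ge2$ eigenvalues different from $1$.

In either case, each of the pieces $T_{Z'}$ and $\Omega^1_{Z'}$ in (5.2) contributes at least two eigenvalues different from $1$. ∎

Let $X^\circ\subset X$ be the open set where $\Gamma$ acts freely, and define
$$Y=X^\circ/\Gamma.$$
This is a smooth connected quasi-projective variety of dimension $8+2r$ with an exact symplectic form.

### 5.2. The class $d\theta$ is nonzero

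The section $Z\subset Q$ gives a section $Z'\subset Q'$, with conormal bundle $W\oplus L$. Let $B$ be the set of nonzero covectors in the summand $L$ over the zero section $Z\subset Z'$. Locally these are the covectors $\lambda\,dz$ with $\lambda\ne0$.

The inclusion $i:B\hookrightarrow X$ is equivariant, and $\mu_3$ fixes $B$ pointwise. The threefold $B$ is isotropic, since it lies in a conormal bundle. The projection $\rho:B\to Z$ is a $\mathbb G_m$-bundle, with
$$\rho_*\mathcal O_B=\bigoplus_{j\in\mathbb Z}L^j,$$
where $\ell$ corresponds to the function $\lambda^{-1}$. The Euler field $e=\lambda\partial_\lambda$ acts on $L^j$ by $-j$.

**Lemma 5.2.** *The class $d(\theta_X|_B)\in H^2(B,\Omega^1_B)$ is nonzero.*

*Proof.* By (5.1), (5.2) and additivity of the Chern character, $\theta_X=\iota_P\operatorname{ch}_2(T_{Q/Z})$. Along $B$ we may take $v_1,v_2$ to have values $\partial_x,\partial_y$. Then $\eta([v_1,v_2])=-\lambda$, and (5.1) gives
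$$P(dx,dy)=\pm\lambda^{-1}.\tag{5.3}$$
Thus, along $B$, contracting a $2$-form from $Q$ with $P$ is the same up to sign as restricting it to $D|_Z$. By Lemma 4.2,
$$\theta_X|_B=\pm\tfrac12\langle\alpha,\alpha\rangle\in H^2(Z,L)\subset H^2(B,\mathcal O_B).$$
This class is nonzero by (e). Since $\iota_e\,d(\theta_X|_B)=-\theta_X|_B$, the lemma follows. ∎

### 5.3. No first-order correction cancels it

**Lemma 5.3.** *If $\beta\in H^1(X,\Omega^1_X)^\Gamma$ and $d\beta=0$, then $P(\beta,\beta)|_B=0$.*

*Proof.* Let $m\in H^1(X,\Omega^1_X)^\Gamma$ be the pullback of $c_1(M)$. By (5.1), $P(m,m)=0$.

**Step 1: $P(\beta,m)|_B=0$.** Let $X_0\supset B$ be the fixed locus of $\mu_3$. It is smooth and symplectic. By (5.2), it has dimension eight and normal bundle $E\oplus E^*$. The two summands are the eigenbundles for the two nontrivial characters of $\mu_3$.

A local $\mu_3$-invariant vector field is tangent to $X_0$. Its Lie derivative acts on the normal bundle and preserves each eigenbundle. It therefore acts on $\det E=M^r$ by a first-order operator, whose symbol is the restriction of the field to $X_0$.

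Represent $\xi=\beta^\sharp$ by a cocycle of $\mu_3$-invariant vector fields. The preceding paragraph shows that $\xi|_{X_0}\in H^1(X_0,T_{X_0})$ lifts to $H^1$ of the Atiyah algebra of $M^r$. The connecting map of the Atiyah sequence is, up to sign, contraction with $r\,c_1(M)$. Hence $P(\beta,m)|_{X_0}=0$.

**Step 2: $i^*\beta\in H^1(B,\Omega^1_B)$ is a multiple of $i^*m$.** By (b), $H^1(B,\mathcal O_B)^G=0$, so $\iota_ei^*\beta=0$. Since also $d\,i^*\beta=0$, Cartan's formula shows that $i^*\beta$ has $\mathbb G_m$-weight zero. Now use the equivariant exact sequence
$$0\to\rho^*\Omega^1_Z\to\Omega^1_B\xrightarrow{\ \iota_e\ }\mathcal O_B\to0.$$
It shows that $i^*\beta$ comes from the $G$-invariant, weight zero part of $H^1(B,\rho^*\Omega^1_Z)$, which is $H^1(Z,\Omega^1_Z)^G$. The class $c_1(L)$ pulls back to zero on $B$. By (c), $i^*\beta=c\,i^*m$ for some $c\in\mathbb C$.

**Step 3.** Replace $\beta$ by $\beta-cm$. By Step 1 and $P(m,m)=0$, this does not change $P(\beta,\beta)|_B$. Now $i^*\beta=0$. So the image of $\beta$ in $H^1(B,\Omega^1_X|_B)$ lifts to a $\Gamma$-invariant class $\nu$ with values in the conormal bundle of $B$. By $\mu_3$-invariance, $\nu\in H^1(B,N^*)^G$, where $N^*$ is the conormal bundle of $B$ in $X_0$.

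The bundle $N^*$ has rank five. Since $B$ is isotropic, the radical $\mathcal K$ of the form $P$ on $N^*$ is a subbundle isomorphic to $T_B$, of rank three. The covectors $dx,dy$ span an equivariant subbundle $\rho^*W\subset N^*$, on which $P$ is nondegenerate by (5.3). Therefore
$$N^*=\rho^*W\oplus\mathcal K.$$
By (b), $H^1(B,\rho^*W)^G=\bigoplus_jH^1(Z,W\otimes L^j)^G=0$. So $\nu$ comes from $H^1(B,\mathcal K)$, and $P(\beta,\beta)|_B=P(\nu,\nu)=0$. ∎

### 5.4. The algebraic case

Suppose $Y$ has a quantization modulo $\hbar^3$. Proposition 2.1 gives a solution of (2.1) on $Y$. Its pullback is a $\Gamma$-invariant solution on $X^\circ$.

By Lemma 5.1 and the vanishing of local cohomology below the codimension, restriction $H^q(X,\Omega^k)\to H^q(X^\circ,\Omega^k)$ is bijective for $q\le2$. So there is a $\Gamma$-invariant solution $\beta$ of (2.1) on $X$. Pulling back to $B$ and using Lemma 5.3, we get
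$$d(\theta_X|_B)=d\bigl(P(\beta,\beta)|_B\bigr)=0.$$
This contradicts Lemma 5.2.

### 5.5. The holomorphic case

Suppose $Y^{an}$ has a quantization modulo $\hbar^3$. Cohomology of vector bundles in degrees $\le2$ is unchanged by removing an analytic subset of codimension $\ge4$ [Sc]. So we again obtain a $\Gamma$-invariant solution $\beta$ of (2.1), now on $X^{an}$. The new point is that $\beta$ may involve infinitely many weights.

As an open subset of the total space of $K_Z$, the threefold $B$ has a canonical holomorphic volume form $\Omega_B$ of weight one. Let $\Sigma\subset B$ be the unit circle bundle of a Hermitian metric. For a $\bar\partial$-closed $(0,2)$-form $u$ on $B$, put
$$\tau(u)=\int_\Sigma u\wedge\Omega_B.$$
By Stokes' theorem, $\tau$ is defined on $H^2(B^{an},\mathcal O)$. It satisfies $\tau(e\cdot u)=-\tau(u)$, so it kills every class $u$ with $du=0$. On $H^2(Z,L)$ it is a nonzero multiple of the Serre trace. Hence (2.1) and the proof of Lemma 5.2 give
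$$\tau\bigl(P(\beta,\beta)|_B\bigr)=\tau(\theta_X|_B)\ne0.\tag{5.4}$$

The circle acts on $X$ by scaling covectors, and this action commutes with $\Gamma$. Represent $\beta$ by a $\Gamma$-invariant Dolbeault cocycle, and let $\beta_N$ be the partial sums of its Fourier series. They are $\Gamma$-invariant cocycles converging locally uniformly to $\beta$. They satisfy $d\beta_N=0$ in cohomology, because the Fourier projectors commute with $\partial$ and $\bar\partial$.

The proof of Lemma 5.3 applies to each $\beta_N$. Indeed, Step 1 is unchanged. Steps 2 and 3 now involve only finitely many weight spaces on $B$. Each is a cohomology group of a vector bundle on $Z$, and so agrees with its algebraic counterpart by GAGA.

Thus $\tau(P(\beta_N,\beta_N)|_B)=0$ for all $N$. Since $\Sigma$ is compact, letting $N\to\infty$ contradicts (5.4). This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

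Let $X$ be projective and symplectic of dimension $2n$. We use two published results.

**Existence** [BK, Theorem 1.8]. For every $p\in[\omega]+\hbar H^2(X,\mathbb C)[[\hbar]]$ there is a quantization whose period $p'$ satisfies $p-p'\in\hbar H^{0,2}(X)[[\hbar]]$.

**The index theorem** [BNT]. Let $\mathcal A$ be a holomorphic quantization with Fedosov class $\vartheta$, and let $u$ be a variable of degree two. There is a trace density map
$$CC^{per}(\mathcal A)\to\mathbb C_X((\hbar))((u))[2n]$$
which carries the negative cyclic complex into $\mathbb C_X((\hbar))[[u]][2n]$. It sends the class of $1$ to
$$\sum_k u^{n-k}\bigl[\sqrt{\operatorname{td}_X}\,e^{\vartheta}\bigr]_{2k}.$$
Here $[\ ]_{2k}$ is the component in $H^{2k}$. Chern classes have the de Rham normalization, in which $c_k$ is $(2\pi i)^k$ times the topological class.

An algebraic quantization is given by differential operators, so it can be analytified. Its period is the algebraic version of the Fedosov class: $\vartheta=\pm\operatorname{Per}(\mathcal A)/\hbar$, with a sign depending on conventions. The sign does not affect what follows, since the odd Chern classes of $X$ vanish.

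The class of $1$ lies in negative cyclic homology. So every period $p$ satisfies, with topological Chern classes,
$$\bigl[\sqrt{\operatorname{td}_X}\,\exp(p/2\pi i\hbar)\bigr]_{2k}=0\qquad\text{for all }k>n.\tag{6.1}$$
This way of extracting vanishing from the index theorem is due to Baranovsky and Ginzburg; see [Ba].

*Proof of (1).* Necessity is (6.1) with $k=n+1$. Multiplied by $(n+1)!\,(2\pi i\hbar)^{n+1}$, that equation reads
$$\Phi(p):=p^{n+1}+\frac{n(n+1)}{24}(2\pi i\hbar)^2c_2\,p^{n-1}+\cdots=0.$$
The omitted terms are polynomial in $p$ and divisible by $\hbar^4$.

Conversely, suppose $\Phi(p)=0$. Choose a period $p'$ with $p-p'\in\hbar H^{0,2}[[\hbar]]$. If $p\ne p'$, let $\hbar^k\delta$ be the leading term of $p-p'$. Then
$$0=\Phi(p)-\Phi(p')=(n+1)\hbar^k\,\omega^n\delta+O(\hbar^{k+1}).$$
But $\omega^n$ trivializes $K_X$, so multiplication by it is an isomorphism $H^{0,2}\to H^{2n,2}$. This is a contradiction, so $p=p'$.

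*Proof of (2).* By Nieper-Wißkirchen [Ni], a positive multiple $q_X$ of the Beauville–Bogomolov form satisfies
$$\int_X\sqrt{\operatorname{td}_X}\,e^a=(1+q_X(a))^n\int_X\sqrt{\operatorname{td}_X}\qquad\text{for all }a\in H^2(X,\mathbb C).\tag{6.2}$$
Moreover $\int_X\sqrt{\operatorname{td}_X}>0$, by Hitchin–Sawon [HS]. For a K3 surface, $q_X(a)=\frac12\int_Xa^2$.

Since (6.2) is a polynomial identity, we may put $a=p/2\pi i\hbar$. Then (6.1) with $k=2n$ shows that every period satisfies $q_X(p)=4\pi^2\hbar^2$. The converse follows by the leading term argument of (1), because $H^{0,2}=\mathbb C\bar\omega$ and $q_X(\omega,\bar\omega)\ne0$.

*Proof of (3).* If an abelian variety is a finite étale cover of $X$, the rational Chern classes of $X$ vanish. Then $\Phi([\omega])=[\omega]^{n+1}=0$.

Conversely, $\Phi([\omega])=0$ implies $c_2\,\omega^{n-1}=0$. By the Beauville–Bogomolov decomposition, a finite étale cover of $X$ is a symplectic product of an abelian variety and irreducible symplectic varieties $(X_j,\omega_j)$ of dimensions $2n_j$. On this cover, $\int c_2(\omega\bar\omega)^{n-1}$ is a combination, with positive coefficients, of the numbers $\int_{X_j}c_2(\omega_j\bar\omega_j)^{n_j-1}$. Each of these is positive, being a positive multiple of the squared $L^2$-norm of the curvature of a hyperkähler metric [HS]. Hence there are no factors $X_j$. ∎

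**Remark.** In [Y2, Question 7.8] it is suggested that the canonical quantization of an abelian surface is really twisted. With "canonical" understood as "of constant period", Theorem B shows that the twisting occurs for K3 surfaces and not for abelian surfaces. We do not compare this notion with the one defined through the formality morphism in [Y4]. Theorem A is independent of any such comparison.
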